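\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\ex}{{\rm e}}
\renewcommand{\d}{{\rm d}}
\newcommand{\1}{\mathbf 1}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
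\newcommand{\wind}{\operatorname{\mathsf{wind}}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\ }

\begin{document}

\title[Disordered Bosons in one dimension]
{Superfluidity of the disordered Bose gas in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In one dimension an arbitrarily weak random potential localises both the ideal
Bose gas and the hard-core gas. Giamarchi and Schulz predicted in 1988 that a
superfluid phase survives in between. We prove that this phase exists in the
thermodynamic limit. For the weakly interacting Bose--Hubbard chain at any
density, and for the Lieb--Liniger gas, the ground state has positive superfluid
density, and its one-particle density matrix decays no faster than a small power
of the distance. This holds for every external potential whose oscillation is at
most a fixed fraction of the mean interaction energy. The proof finds a Markovian
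loop soup on a one-way space-time torus inside the interacting gas. We then prove
a delocalisation theorem for its edge occupation numbers, which allows hard
constraints, arbitrary linear forces and dependent defects.
\end{abstract}
\maketitle

\section{Introduction}

A basic question on disordered quantum systems is whether repulsion between
particles can undo Anderson localisation. For Bosons on a line at zero
temperature, Giamarchi and Schulz \cite{GS} argued that it can, and their
superfluid phase is part of the accepted phase diagram \cite{FWGF,RSZ}. To our
knowledge its existence in the thermodynamic limit has not been proved; the known
rigorous results are reviewed in Section~\ref{S-disc}. This paper gives a proof.

Our starting point is an idea of Adams and Vogel \cite{AV}. They adjoin to space a
discrete time torus, which the walk traverses in one direction only, and they
recover the Bosonic loop measure from the Markovian loop measure of this
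non-symmetric walk. We use the correspondence in the opposite direction and keep
the mesh of the torus finite. We show that the interacting gas \emph{contains}
such a space-time loop soup, up to a slowly varying weight. In one space
dimension the space-time graph is two-dimensional, and superfluidity becomes a
statement of Kosterlitz--Thouless type about the soup.

\subsection{Notation and set up}

Let $\Lambda=\Z/L\Z$, with distance $|x-y|$. We consider $N\ge1$ Bosons at density
$\rho=N/L$, with repulsion $U>0$, in a potential $V\colon\Lambda\to\R$. The
Hamilton operator is
\begin{equation}\label{H}
\begin{split}
H&=\sum_{i=1}^N\big(-\Delta_i+V(x_i)\big)+U\sum_{i<k}\1\{x_i=x_k\}\\
 &=\sum_{x\in\Lambda}\Big[(a_{x+1}-a_x)^*(a_{x+1}-a_x)+V(x)n_x
   +\tfrac U2n_x(n_x-1)\Big],
\end{split}
\end{equation}
where $a_x$ is the annihilation operator and $n_x=a_x^*a_x$. By the
Perron--Frobenius theorem, $H$ has a unique positive normalised ground state
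$\psi$, which also minimises the energy among non-symmetric wave functions. The
\emph{one-particle reduced density matrix} is
$\rho^{(1)}(x,y)=\langle\psi,a_x^*a_y\psi\rangle$.

Let $H(\theta)$ be obtained from $H$ by multiplying the two hopping terms across
one bond by $\ex^{\pm{\rm i}\theta}$. Its lowest Bosonic eigenvalue $E(\theta)$
does not depend on the bond. The \emph{superfluid density} of a sequence of
systems is
\[
\rho_{\rm s}=\liminf_{\theta\to0}\,\theta^{-2}\,\liminf_{L\to\infty}
 L\big(E(\theta)-E(0)\big).
\]
We write $\osc V=\max V-\min V$ and
\begin{equation}\label{scales}
g=U\rho,\qquad \ell=\lceil g^{-1/2}\rceil,\qquad \tau=\ell^2,\qquad
\nu=\rho\ell\ge\sqrt{\rho/U}.
\end{equation}
Thus $\ell$ is the healing length and $\nu$ is the number of particles per healing
length.

\begin{definition}[\textbf{Space-time graph and flows}]
Let $K,M$ be even and $\T_K=\Z/K\Z$. The graph $\Gc$ has the vertices
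$(b,i)\in\T_K\times\T_M$ with $b+i$ even. We call $b$ the column and $i$ the row.
The set $\Ec$ of edges consists of the arrows $(b,i)\to(b\pm1,i+1)$.

A \emph{flow} is a vector $j\in\R^\Ec$. Its divergence $\dv j$ is outflow minus
inflow. Its \emph{flux} is the sum of $j_e$ over the edges entering row $0$, and
$\wind(j)$ is the net flow from column $0$ to column $1$. A \emph{sector} is the
set of all flows with a given divergence and a given flux.
\end{definition}

We draw $\Gc$ as a rotated square lattice on the flat torus
$\R^2/(K\Z\times M\Z)$. Edges are identified with their midpoints and faces with
their centres. For a function $u$ on the set $\Fc$ of faces, $(\partial u)_e$ is
the value of $u$ to the right of $e$ minus its value to the left. The flow
$\partial u$ has zero divergence, flux and winding.

A random subset $B$ of a finite set is \emph{$p$-sparse} if
$\P(A\subset B)\le p^{|A|}$ for all $A$. By a union bound, a union of $r$ sets that
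are $p$-sparse is $rp^{1/r}$-sparse. The same holds for the neighbourhood of a
$p$-sparse set under a symmetric relation of degree at most $r$.

\subsection{Overview}

Section~\ref{S-results} states the main result, Theorem~\ref{THM-main}, and the
two theorems from which it follows. Theorem~\ref{THM-flow} concerns integer flows
on $\Gc$ and involves no quantum mechanics. Theorem~\ref{THM-embed} constructs such
a flow from the Bose gas. Section~\ref{S-phys} recalls the path representation and
discusses earlier work. All proofs are in Section~\ref{S-proofs}.

\section{Results}\label{S-results}

\subsection{The superfluid phase}

\begin{theorem}[\textbf{Superfluidity}]\label{THM-main}
Let $g_0,\eta>0$. There are $\delta,c,C\in(0,\infty)$, depending only on $g_0$ and
$\eta$, such that the following holds whenever
\begin{equation}\label{hyp}
U\rho\le g_0,\qquad U\le\delta\rho,\qquad \osc V\le\frac{U\rho}{100},
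\qquad L\ge C\ell .
\end{equation}
\begin{enumerate}
\item[(a)] For all $x,y\in\Lambda$ with $|x-y|\ge12\ell$,
\[
\rho^{(1)}(x,y)\ge c\rho\,\Big(\frac{|x-y|}{\ell}\Big)^{-\eta}.
\]
\item[(b)] For all $|\theta|\le\pi$,
\[
E(\theta)-E(0)\ge\frac{c\,\theta^2}{\ell L}.
\]
\end{enumerate}
In particular $\rho_{\rm s}>0$ in the thermodynamic limit.
\end{theorem}

\begin{example}
(i) Fix any density and let $U$ be small. If the $V(x)$ are i.i.d.\ with values in
$[0,U\rho/100]$, the theorem applies to every realisation. It applies equally to
periodic and quasi-periodic potentials.

(ii) Let $\osc V\le W$, with $W$ arbitrarily large. The theorem applies with
$U=100W/\rho$ once $\rho$ is large. So bounded disorder of any strength is
overcome at high density.

(iii) For $V=0$ and $\rho=1$, the chain at unit filling is superfluid for small
$U$. For large $U$ it is a Mott insulator \cite{FFU}.
\hfill$\clubsuit$
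\end{example}

The constants are uniform as $\rho\to0$, which allows a continuum limit.

\begin{corollary}[\textbf{Lieb--Liniger gas}]\label{COR}
Consider Bosons at density $\mathsf r$ on a circle of length $\mathsf L$, with
Hamilton operator
$\sum_i(-\partial_i^2+\mathsf V(x_i))+\mathsf u\sum_{i<k}\delta(x_i-x_k)$ and
$\mathsf V$ continuous. Put $\xi=(\mathsf{ur})^{-1/2}$, and take the constants of
Theorem~\ref{THM-main} for $g_0=1$. If $0<\mathsf u\le\delta\mathsf r$,
$\osc\mathsf V\le\mathsf{ur}/100$ and $\mathsf L>C\xi$, then
\[
\rho^{(1)}(x,y)\ge c\,\mathsf r\,(|x-y|/\xi)^{-\eta}
\qquad\text{and}\qquad
E(\theta)-E(0)\ge c\,\theta^2/(\xi\mathsf L)
\]
for almost all $x,y$ with $|x-y|>12\xi$ and all $|\theta|\le\pi$.
\end{corollary}

\begin{remark}
These results establish the phase but not its boundary. The expected exponent is
of order $\sqrt{U/\rho}$, and the expected superfluid density is close to $\rho$.
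We prove neither, and we do not treat unbounded potentials.\hfill$\diamond$
\end{remark}

\subsection{Delocalisation of integer flows}

A divergence-free integer flow on $\Gc$ is locally the gradient of a height
function. Delocalisation of integer height functions was first proved by
Fr\"ohlich and Spencer \cite{FS}, and other proofs appear in \cite{La,AHPS,EL}.
Shifted Gaussian models are treated in \cite{GSe}, and disordered or non-convex
models in \cite{DG,DEG}. Our flow has three features that prevent us from
applying these results. Particle numbers cannot be negative, which imposes hard
constraints. The potential and the direction of time produce linear forces of
unknown size. Finally, the defects depend on the flow itself, and we only know
that they are sparse. The next definition allows all three.

\begin{definition}[\textbf{Box ensemble}]
A \emph{box ensemble} is a random integer flow $m$ together with a random
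environment $\omega$. The environment determines finite intervals
$I_e\subset\Z$, a vector $\alpha\in\R^\Ec$ and a sector $\Sigma$. Given $\omega$,
the law of $m$ is proportional to $\ex^{\langle\alpha,m\rangle}$ on
$\Sigma\cap\prod_eI_e$. For any sector $\Sigma'$ we put
\[
Z_\omega(\Sigma')=\sum_{m\in\Sigma'\cap\prod_eI_e}\ex^{\langle\alpha,m\rangle}.
\]
An edge $e$ is \emph{$S$-tight} if $[m_e-3S,m_e+3S]\cap\Z\not\subset I_e$.
\end{definition}

For distinct vertices $v,v'$ in the same row, let $\Sigma^\pm$ be the sectors
obtained from $\Sigma$ by adding $\pm(\delta_v-\delta_{v'})$ to the divergence and
keeping the flux. Let $\Oc$ be the event that $|I_e|>1$ for all edges at $v$ and
$v'$. Define
\begin{equation}\label{GPhi}
G(v,v')=\E\Big[\1_\Oc\,
 \frac{Z_\omega(\Sigma^+)+Z_\omega(\Sigma^-)}{Z_\omega(\Sigma)}\Big],\qquad
\varphi(\theta)=\E\,\Big|\E\big[\ex^{{\rm i}\theta\wind(m)}\,\big|\,\omega\big]\Big| .
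\end{equation}

\begin{theorem}[\textbf{Delocalisation}]\label{THM-flow}
There are absolute constants $p_0,S_0,K_0,c,C\in(0,\infty)$ with the following
property. Let $S\ge S_0$, $K\ge K_0$ and $M\ge5K$. If the $S$-tight edges of a box
ensemble form a $p_0$-sparse set, then
\begin{enumerate}
\item[(a)] $G(v,v')\ge|v-v'|^{-C/S^2}$ for all distinct $v,v'$ in the same row;
\item[(b)] $\varphi(\theta)\le2\exp(-c\,\theta^2M/K)$ for $|\theta|\le\pi$.
\end{enumerate}
\end{theorem}

\subsection{Space-time loops inside the Bose gas}

\begin{theorem}[\textbf{Space-time representation}]\label{THM-embed}
Let $g_0,S,p>0$. There are $\delta,c,C$, depending only on $g_0,S,p$, such that the
following holds under \eqref{hyp}. Let $|x-y|\ge12\ell$. There is an even
$K\in[L/(5\ell),L/(3\ell)]$ and, for every sufficiently large multiple $M$ of $6$,
a box ensemble on $\Gc$ whose $S$-tight edges are $p$-sparse and which satisfies,
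with $\beta=M\tau$,
\begin{equation}\label{embed}
\frac{\tr(a_x^*a_y\ex^{-\beta H})}{\tr\ex^{-\beta H}}\ge c\rho\,G(v,v'),\qquad
\frac{\tr\ex^{-\beta H(\theta)}}{\tr\ex^{-\beta H}}\le\varphi(\theta).
\end{equation}
Here $v\ne v'$ are vertices in row $0$ with $|v-v'|\le|x-y|/\ell$.
\end{theorem}

\begin{remark}
The flow $m$ counts selected particles as they pass from one space-time block to
the next. The main factor in its weight \eqref{Wv} is
$\prod_vk_v!/\prod_em_e!$, where $k_v$ is the number of visits to $v$. This is the
weight of the edge occupation numbers of a Markovian loop soup \cite{LJ}, here
with open paths added. It is also what one obtains by expanding a moment of a
non-symmetric complex Gaussian measure on $\Gc$, of the kind used in \cite{AV}.
\hfill$\diamond$
\end{remark}

\begin{remark}
Several ingredients are borrowed. Removing integrality scale by scale follows the
strategy of \cite{FS}, although we use no Coulomb gas expansion. The hierarchy of
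isolated defects goes back to G\'acs; see \cite{DRS}. Two-sided shifts are due to
Pfister \cite{Pf}, and \cite{MP} treats real heights with hard constraints.
Splitting a weight into a regular part and a positive remainder comes from
\cite{ISV}, and splitting a flat part off a kernel comes from \cite{Nu}.
Section~\ref{S-apriori} uses the Schr\"odinger inequality of \cite{HO}, local
exclusion as in \cite{LS}, and the conjugation method of \cite{Da}. The step that
we believe to be new is Step~3 in Section~\ref{S-flow}. It removes one integrality
constraint exactly, at the price of freezing an annulus, so that no effective
interaction accumulates over the scales.\hfill$\diamond$
\end{remark}

\section{The physical background}\label{S-phys}

\subsection{Bosons as interacting paths}\label{S-paths}

Let $\P^{(t)}_{x,y}$ be the law of the walk with generator $\Delta$ started at $x$,
run for time $t$, and restricted to the event that it ends at $y$. Let
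$\beta=M\tau$. A \emph{configuration} consists of $N$ labelled \emph{points} of
$\Lambda$ for each $i\in\T_M$, called \emph{slice} $i$, a bijection from each slice
to the next, and a path of duration $\tau$ for each matched pair. These paths are
the \emph{steps}, and those from slice $i$ to slice $i+1$ form \emph{slab} $i$. The
weight of a configuration is
\begin{equation}\label{FK}
\frac1{(N!)^M}\prod_{\text{steps }X}\P^{(\tau)}_{X_0,X_\tau}(\d X)\,
 \ex^{-\int_0^\tau V(X_s)\d s}
 \prod_{\{X,X'\}\text{ in one slab}}\ex^{-U\int_0^\tau\1\{X_s=X'_s\}\d s}.
\end{equation}
Inserting the symmetriser at each slice, the Feynman--Kac formula \cite{Gi} gives
three identities.
\begin{itemize}
\item The total weight is $Z=\tr\ex^{-\beta H}$. We write $\P$ and $\E$ for the
normalised measure.
\item $\tr\ex^{-\beta H(\theta)}/Z=\E[\ex^{{\rm i}\theta\mathcal W}]$, where
$\mathcal W$ is the net number of jumps across a fixed bond.
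\item $\tr(a_x^*a_y\ex^{-\beta H})$ is the total weight when slice $0$ has $N-1$
labelled points, with factor $1/(N-1)!$, and one further step starts at $x$ and one
further step ends at $y$ at time $0$.
\end{itemize}

We use two standard random walk estimates, for $L\ge\ell$. First, the mass of
$\P^{(t)}_{x,y}$ is at most $Ct^{-1/2}$ for $t\le4\tau$. Second, if $x,y$ lie in an
interval at distance at least $\ell$ from its complement and $|x-y|\le A\ell$, then
\begin{equation}\label{stay}
\P^{(\tau)}_{x,y}(\text{the path stays in the interval})\ge c(A)/\ell .
\end{equation}
Since $\int_0^t(s(t-s))^{-1/2}\d s=\pi$, the first estimate implies the following.
If $t\le4\tau$ and $Q\le C'\ell\,\P^{(t)}_{x,y}$ is a probability measure, then for
every fixed path $X'$,
\begin{equation}\label{meet}
\int Q(\d X)\;U\int_0^t\1\{X_s=X'_s\}\,\d s\le CC'U\ell=CC'g\tau/\nu .
\end{equation}
Note that $1\le g\tau\le(1+\sqrt{g_0})^2$.

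\subsection{Localisation and superfluidity -- discussion}\label{S-disc}

Let the $V(x)$ be i.i.d.\ with a bounded, compactly supported density. For $U=0$
the one-particle operator is localised at every strength of disorder \cite{KS}.
For $U=\infty$ the gas maps to free Fermions and is localised again. Klein and
Perez \cite{KP} proved exponential decay of ground state correlations on the
lattice. Seiringer and Warzel \cite{SW} proved exponential decay of $\rho^{(1)}$
and $\rho_{\rm s}=0$ in the continuum, given one-particle localisation. Thus both
solvable limits are insulating, and the phase predicted in \cite{GS} is not a
small perturbation of either of them at fixed disorder. It is seen numerically as
a re-entrant region \cite{RSZ}.

The closest positive results are those of Seiringer, Yngvason and Zagrebnov
\cite{SYZ} and of K\"onenberg, Moser, Seiringer and Yngvason \cite{KMSY}. They
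prove condensation and superfluidity for the Lieb--Liniger gas in a random
potential in a mean-field limit, where the coupling vanishes as $N\to\infty$ and
the gas condenses completely. The recent proof of condensation in the
thermodynamic limit \cite{OAI} concerns three dimensions. In one dimension at
fixed coupling no condensate is expected. One then has to control quantum phase
slips on all scales, and this is the task of Theorem~\ref{THM-flow}.

\section{Proofs}\label{S-proofs}

Section~\ref{S-flow} proves Theorem~\ref{THM-flow}. Section~\ref{S-apriori}
contains estimates on the Bose gas, which Section~\ref{S-embed} uses to prove
Theorem~\ref{THM-embed}. The main results follow in Section~\ref{S-end}.

\subsection{Integer flows}\label{S-flow}

\begin{proof}[Proof of Theorem~\ref{THM-flow}]
All constants in this proof are absolute. We fix $r_0$ large, put $p_0=r_0^{-20}$
and $K_0=10r_0$, and then take $S_0$ large. Let
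\[
r_{k+1}=r_k^{3/2},\qquad \bar r_k=r_k^{5/4},
\]
and let $k_*$ be the largest $k$ with $r_k\le K/10$. We write $B(z,r)$ for a closed
disc in the torus.

For a subset $R$ of the torus, let $\Ec(R)$ be the set of edges whose dual segment,
joining the two adjacent faces, lies in $R$. For $P\subset R$ define the group
\[
\Gamma(P,R)=\big\{\zeta\in\R^\Ec:\ \zeta=0\text{ on }\Ec(R),\
 \zeta-\partial u\in\Z^\Ec\text{ for some }u\in\R^\Fc\text{ vanishing on }P\big\}.
\]
One should think of $R$ as frozen, and of $P$ as the part of $R$ where integrality
of the heights is still felt.

Given $\omega$, assign the mass $\ex^{\langle\alpha,m\rangle}/Z_\omega(\Sigma)$ to
every $m\in\prod_eI_e$, whatever its sector. We shall apply Markov kernels to this
measure which add flows of the form $\partial u$. They preserve sectors and
winding. The symbols $\P,\E$ refer to the restriction to $\Sigma$, which is a
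probability measure.

\step{Step 1: Passing to real flows.}
Sample $t\in[0,1)^\Fc$ with density proportional to
$\ex^{\langle\alpha,\partial t\rangle}$, and put $j=m+\partial t$. Let $(\xi_e)$ be
i.i.d., independent of everything else, with density proportional to
$\mathsf b(\xi)=(1-\xi^2)_+^{1000}$. Define
\[
s_e=j_e-S\xi_e,\qquad
w_e(y)=\ex^{\alpha_ey}\,\mathsf b\big((y-s_e)/S\big),\qquad
Y_e=(1-|\xi_e|)^{-2}.
\]
The $Y_e$ are i.i.d.\ and $\E Y_e^{400}<\infty$. Let $D_0$ be the set of edges with
$[s_e-S-1,s_e+S+1]\cap\Z\not\subset I_e$. These edges are $S$-tight, since
$|s_e-m_e|\le S+1$. Hence $D_0$ is $r_0^{-20}$-sparse.

For $k=0,\dots,k_*$ we construct a \emph{history}, which is $(\omega,s)$ for $k=0$,
and a current flow, still called $j$. The history determines a set $D_k$ of
remaining defects and sets $J_0,\dots,J_{k-1}$ of released defects. The points of
$J_i$ are more than $r_{i+1}$ apart. We put
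\[
P_k=\bigcup_{z\in D_k}B(z,4r_k),\qquad
R_k=P_k\cup\bigcup_{i<k}\bigcup_{z\in J_i}B(z,\bar r_i),\qquad
w^{(k)}(j)=\prod_{e\notin\Ec(R_k)}w_e(j_e).
\]
The following property will be maintained.
\begin{quote}
$(*_k)$\ For a fixed history, the measure of the current flow is
$w^{(k)}(j)\,\lambda_k(\d j)$, where $\lambda_k$ is invariant under translations by
$\Gamma(P_k,R_k)$. Moreover $j_e=s_e+S\xi_e$ for $e\notin\Ec(R_k)$.
\end{quote}
Here the measures for fixed history are densities with respect to
$\P(\d\omega)\,\d s$.

We check $(*_0)$. For fixed $(\omega,s)$, the pair $(m,t)$ has a density
proportional to $\prod_ew_e(j_e)\1\{m_e\in I_e\}$ with respect to counting measure
times Lebesgue measure. For $e\notin D_0$ the indicator can be dropped, because
$w_e(j_e)>0$ forces $m_e\in I_e$. Let $\zeta=\partial u+\kappa\in\Gamma(P_0,R_0)$,
with $\kappa$ integer and $u=0$ on $P_0$. The map
\[
(m,t)\mapsto\big(m+\kappa+\partial\lfloor t+u\rfloor,\ t+u-\lfloor t+u\rfloor\big)
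\]
preserves the reference measure and adds $\zeta$ to $j$. It fixes $m_e$ for
$e\in D_0$ and $j_e$ for $e\in\Ec(R_0)$. This proves $(*_0)$.

\step{Step 2: Collapsing the released discs.}
Define a map $\Phi_i$ of the torus as follows. Around each $z\in J_i$ it sends
$B(z,2\bar r_i)$ to $z$, and it stretches the rest of $B(z,r_{i+1}/2)$ onto the
whole disc, affinely in the radius. Elsewhere it is the identity. It moves points
by at most $2\bar r_i$ and has Lipschitz constant at most $(1-4r_i^{-1/4})^{-1}$.

Let $\Psi_k=\Phi_{k-1}\circ\dots\circ\Phi_0$. For large $r_0$, this map is
$2$-Lipschitz and moves points by at most $r_k$. For $i<k$ and $z\in J_i$ we have
$\Psi_i(B(z,\bar r_i))\subset B(z,2\bar r_i)$. Therefore $\Psi_k$ is constant on
$B(z,\bar r_i)$.

\step{Step 3: Releasing isolated defects.}
Let $k<k_*$ and assume $(*_k)$. Call $z\in D_k$ \emph{isolated} if no other point of
$D_k$ is within distance $r_{k+1}$. For each isolated $z$ and each radius
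\begin{equation}\label{radii}
r\in\{8r_k,8^2r_k,\dots\}\quad\text{with}\quad 3r\le\bar r_k,
\end{equation}
define the \emph{trial function}
\[
\chi(\cdot)=\min\big\{1,\,(2-|\Psi_k(\cdot)-z|/r)_+\big\}.
\]
There are at least $\frac1{10}\log r_k$ such radii. We have
$|\partial\chi_e|\le3/r$, and $\partial\chi$ is supported on edges whose dual
segments lie in the annulus $r/2\le|\cdot-z|\le3r$. So different trials have
disjoint supports. The function $\chi$ equals $1$ on $B(z,4r_k)$, vanishes on the
other discs of $P_k$, and is constant on every disc of $R_k$. Hence
$\partial\chi\in\Gamma(P_k,R_k)$.

Let $w_\chi$ be the product of the $w_e$ over the support of $\partial\chi$. Sample
independent uniform variables $t_\chi\in[0,1)$ and take
$j'=j+\sum_\chi t_\chi\partial\chi$ as the new flow. \emph{Accept} each trial,
independently, with probability
\[
\frac{\underline w_\chi(j')}{w_\chi(j)},\qquad\text{where}\quad
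\underline w_\chi(j')=\min_{0\le y\le1}w_\chi(j'-y\,\partial\chi).
\]
Taking $y=t_\chi$ shows that this ratio is at most $1$. Add the list of accepted
trials to the history. Let $J_k$ be the set of isolated points with an accepted
trial. Let $D_{k+1}$ be a maximal subset of $D_k\setminus J_k$ whose points are more
than $3r_{k+1}$ apart, chosen by a fixed rule. Then $P_{k+1}$ contains
$B(z,\bar r_k)$ for every $z\in D_k\setminus J_k$. Consequently $R_{k+1}\supset R_k$,
and $\Ec(R_{k+1})$ contains the supports of all trials. This gives the second part
of $(*_{k+1})$.

For the first part, fix the history and the values $t_\chi$ of the rejected
trials. An accepted trial contributes the factor $\underline w_\chi(j')$. A rejected
one contributes $w_\chi(j'-t_\chi\partial\chi)-\underline w_\chi(j')$. So the measure
of $j'$ has the form
\[
w^{(k+1)}(j')\,F(j')\,\bar\lambda(\d j').
\]
Here $F$ depends only on the coordinates in $\Ec(R_{k+1})$, and $\bar\lambda$ is the
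image of $\lambda_k$ times Lebesgue measure in the accepted $t_\chi$. The measure
$\bar\lambda$ is invariant under $\Gamma(P_k,R_k)$. It is also invariant under all
real multiples of each accepted $\partial\chi$, because $\lambda_k$ is invariant
under the integer multiples.

Now let $\zeta\in\Gamma(P_{k+1},R_{k+1})$, with function $u$. For $z\in J_k$, the
faces in $B(z,4r_k)$ are connected by dual segments inside this disc, and $\zeta$
vanishes there. So $u$ is congruent modulo $1$ to a constant $u_z$ on this disc.
Choose an accepted trial $\chi_z$ at $z$. Then $u-\sum_zu_z\chi_z$ is integer on
$P_k$, and therefore
\[
\zeta-\sum_{z\in J_k}u_z\,\partial\chi_z\in\Gamma(P_k,R_k).
\]
Thus $\bar\lambda$ is invariant under $\zeta$, and so is $F$. Integrating over the
rejected $t_\chi$ proves $(*_{k+1})$.

\step{Step 4: The set $D_k$ is $r_k^{-20}$-sparse.}
We argue by induction. Call $z$ \emph{rough} if
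$\sum_{e\in\Ec(B(z,3r))}Y_e>C_0r^2$ for some radius in \eqref{radii}. For a suitable
$C_0$, the Marcinkiewicz--Zygmund inequality for the $400$th moment gives
$\P(z\text{ rough})\le r_k^{-310}$. These events are independent for points more
than $r_{k+1}$ apart.

For a trial $\chi$ let
$\phi_\chi(y)=\log\big(w_\chi(j+y\,\partial\chi)/w_\chi(j)\big)$. By $(*_k)$, for any
integers $y_\chi$,
\begin{equation}\label{Ward}
\E\Big[\exp\sum_\chi\phi_\chi(y_\chi)\,\Big|\,\text{history at level }k\Big]\le1 .
\end{equation}
If the centre of $\chi$ is not rough, then $\sum_eY_e(\partial\chi_e)^2\le9C_0$. For
$|y|\le S_1:=\lfloor S/(6\sqrt{C_0})\rfloor$ we then have
$|y\,\partial\chi_e|/S\le(1-|\xi_e|)/2$ for every $e$. Since
$(\log\mathsf b)''(\xi)\ge-2000(1-|\xi|)^{-2}$, the second part of $(*_k)$ yields
\[
\phi_\chi(y)\ge y\,\phi_\chi'(0)-Cy^2/S^2\qquad\text{for }|y|\le S_1 .
\]
There are two cases. If $|\phi'_\chi(0)|\le S^{-1/2}$, the trial is accepted with
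probability at least $\min_{|y|\le1}\ex^{\phi_\chi(y)}\ge1-2S^{-1/2}$. Otherwise
$\max_\pm\phi_\chi(\pm S_1)\ge c\sqrt S-C$. Summing \eqref{Ward} over the signs, we
see that the second case occurs for $h$ given trials with conditional probability
at most $(2\ex^{C-c\sqrt S})^h$. Hence, given the history, $h$ prescribed trials all
have non-rough centres and are all rejected with probability at most
$(3S^{-1/2})^h$. For large $S_0$, it follows that $h$ prescribed isolated points are
all non-rough and outside $J_k$ with conditional probability at most $r_k^{-20h}$.

Let $A$ be a set whose points are more than $3r_{k+1}$ apart. Suppose that
$A\subset D_{k+1}$, and split it into its non-rough part $A'$ and its rough part
$A''$. Each point of $A'$ is either isolated and outside $J_k$, or has a partner in
$D_k$ within distance $r_{k+1}$. There are at most $Cr_k^3$ choices for a partner,
and all the points and partners are distinct. So the event for $A'$ has
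probability at most
\[
\big(r_k^{-40}+Cr_k^3r_k^{-40}\big)^{|A'|}\le r_k^{-36|A'|}.
\]
The event for $A''$ has probability at most $r_k^{-310|A''|}$. We use
$\min\{a,b\}\le a^{0.9}b^{0.1}$ and sum over the splittings, and obtain
\[
\P(A\subset D_{k+1})\le(2r_k^{-31})^{|A|}\le r_{k+1}^{-20|A|}.
\]

\step{Step 5: Proof of (a).}
From now on $w,\lambda,\Psi,\Gamma$ refer to level $k_*$. For $\zeta\in\Gamma$ put
$X_\zeta=\sqrt{w(j+\zeta)w(j-\zeta)}/w(j)$. The forces $\alpha$ cancel in this ratio.
The identity
$(1-(\xi+y)^2)(1-(\xi-y)^2)=((1-\xi)^2-y^2)((1+\xi)^2-y^2)$ gives
\begin{equation}\label{second}
1\ge X_\zeta\ge\prod_e\big(1-Y_e\zeta_e^2/S^2\big)_+^{1000}.
\end{equation}

Choose coordinates $(y_1,y_2)$ with $v=(0,0)$ and $v'=(d,0)$, where
$2\le d=|v-v'|\le K/2$. Define a function with values in $\R/\Z$ by
\[
\Theta(y)=\frac12+\frac{y_2}{2\min\{y_1,d-y_1\}}
\quad\text{if }|y_2|<\min\{y_1,d-y_1\},
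\]
and $\Theta=0$ elsewhere. It is continuous away from $v,v'$ and has degrees $\pm1$,
of opposite signs, around these points. Its gradient is at most $C$ divided by the
distance to $\{v,v'\}$.

Let $\Ac$ be the event that $D_{k_*}$ has no point in the band $|y_2|\le2K$, and
that for all $k<k_*$ the set $D_k$ has no point within distance $r_{k+1}$ of $v$ or
$v'$. It depends only on the history, and $\Ac\subset\Oc$. Since
$K\le10r_{k_*}^{3/2}$, Step~4 gives $\P(\Ac^c)\le C\sum_kr_k^{-17}\le1/4$.

On $\Ac$, each $\Phi_k$ multiplies the distance of any point from $v$ or $v'$ by at
least $1-4r_k^{-1/4}$. So $\Psi$ at most halves these distances, and it is the
identity near $v$ and $v'$. Let $\zeta_e$ be the increment of a continuous lift of
$\Theta\circ\Psi$ along the dual segment of $e$. The function $\Theta\circ\Psi$
vanishes on $P_{k_*}$ and is constant on each disc of $R_{k_*}$, so
$\zeta\in\Gamma$. The flow $\zeta$ has divergence $\pm(\delta_v-\delta_{v'})$ and
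zero flux. It also satisfies the deterministic bound
\[
|\zeta_e|\le\sigma_e:=\frac{C\,\1\{|e-v|\le3d\}}{\min\{|e-v|,|e-v'|\}},
\qquad \sum_e\sigma_e^2\le C\log d,\qquad\sum_e\sigma_e^4\le C .
\]
By invariance, the mass of $\Sigma^+\cup\Sigma^-$ for a history in $\Ac$ equals
$\int_\Sigma(w(j+\zeta)+w(j-\zeta))\,\lambda(\d j)$. Hence
$G(v,v')\ge2\,\E[\1_\Ac X_\zeta]$.

Let $\Ac'$ be the part of $\Ac$ on which $Y_e\sigma_e^2\le S^2/2$ for all $e$.
Markov's inequality for $Y_e^2$ gives $\P(\Ac')\ge3/4-CS^{-4}\ge1/2$. On $\Ac'$ we
have $X_\zeta\ge\exp(-2000S^{-2}\sum_eY_e\sigma_e^2)$. Jensen's inequality,
conditionally on $\Ac'$, now gives $G(v,v')\ge\exp(-CS^{-2}\log d)$.

\step{Step 6: Proof of (b).}
Choose $n=\lfloor M/(5K)\rfloor$ disjoint horizontal bands of height $5K$. For the
$i$th band, let $\Theta_i$ increase linearly from $0$ to $1$ across its central strip
of height $K$, and vanish modulo $1$ elsewhere. Call the band \emph{clean} if it
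contains no point of $D_{k_*}$. For a clean band, $\Theta_i\circ\Psi$ defines a flow
$\zeta^i\in\Gamma$ as in Step~5. It is supported in the band and has zero divergence
and flux. Moreover $\wind(\zeta^i)=\pm1$ and $|\zeta^i_e|\le C/K$.

Condition on the history and on the orbit of $j$ under the integer combinations of
the $\zeta^i$. By $(*_{k_*})$ the coordinates along the orbit are independent. If
$\pi$ is the law of the $i$th coordinate, then
$\pi\ge\frac12\sum_h\min\{\pi_h,\pi_{h+1}\}(\delta_h+\delta_{h+1})$. It follows that
\[
\Big|\sum_h\pi_h\ex^{{\rm i}\theta h}\Big|
\le1-\Big(1-\cos\frac\theta2\Big)\sum_h\min\{\pi_h,\pi_{h+1}\}
\le1-\frac{\theta^2}{20}\sum_h\sqrt{\pi_{h-1}\pi_{h+1}},
\]
where we used $\sqrt{\pi_{h-1}\pi_{h+1}}\le\pi_h$. The last sum is the conditional
mean of $X_{\zeta^i}$. Therefore
\[
\varphi(\theta)\le\E\prod_{i\text{ clean}}\big(1-\theta^2X_{\zeta^i}/20\big).
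\]
By Step~4, the bands that are not clean form a $Cr_0^{-17}$-sparse set. By
\eqref{second}, a clean band has $X_{\zeta^i}\ge1/2$ unless the sum of the $Y_e$ over
it exceeds $cS^2K^2$. The latter events are independent and have probability at
most $C/S^2$. So, for large $r_0$ and $S_0$, at least $n/2$ bands are clean with
$X_{\zeta^i}\ge1/2$, except with probability at most $\ex^{-n}$. We conclude that
$\varphi(\theta)\le(1-\theta^2/40)^{n/2}+\ex^{-n}$, which proves (b).
\end{proof}

\subsection{Density and path estimates}\label{S-apriori}

We assume \eqref{hyp} with $\delta\le1/16$ and $C$ large, so that $\nu\ge4$. We add a
constant to $V$ so that $\min V=0$. Until further notice, constants depend only on
$g_0$. Let $E_k$ be the ground state energy of $k$ particles, and put
$\mu_k=E_k-E_{k-1}$.

Call $f\colon\Lambda\to[0,1/200]$ \emph{tame} if $f(y)\le\ex^{|x-y|/\ell}f(x)$ for
all $x,y$. We write $n(f)=\sum_xf(x)n_x$ and $\|f\|_1=\sum_xf(x)$.

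\begin{lemma}\label{L-dens}
For every potential with values in $[0,g/50]$ we have $\mu_k\le2g$ for $k\le N+1$,
and for tame $f$,
\[
c\rho\|f\|_1\le\langle\psi,n(f)\psi\rangle\le C\rho\|f\|_1 .
\]
\end{lemma}

\begin{proof}
Let $\psi_k$ be the $k$-particle ground state. In this state put
\[
\varrho_k(x)=\langle n_x\rangle,\qquad
\epsilon_k(x)=\big\langle(a_{x+1}-a_x)^*(a_{x+1}-a_x)+\tfrac U2n_x(n_x-1)\big\rangle\ge0 .
\]
We need three inequalities. First, the non-symmetric trial state
$\psi_{k-1}\otimes u$, with $u$ real and normalised, gives
\begin{equation}\label{add}
\mu_k\le\|\nabla u\|^2+\sum_x\big(V(x)+U\varrho_{k-1}(x)\big)u(x)^2 .
\end{equation}
With constant $u$ this shows $\mu_k\le2g$ for $k\le N+1$.

Second, $\langle a_x\psi_k,Ha_x\psi_k\rangle\ge E_{k-1}\varrho_k(x)$, that is,
$\langle a_x^*[a_x,H]\rangle\le\mu_k\varrho_k(x)$. We have
$[a_x,H]=-(\Delta a)_x+V(x)a_x+Un_xa_x$ and
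\[
2\operatorname{Re}\langle a_x^*(a_x-a_y)\rangle
=\langle(a_x-a_y)^*(a_x-a_y)\rangle+\varrho_k(x)-\varrho_k(y).
\]
Dropping non-negative terms, we obtain
\begin{equation}\label{schr}
\epsilon_k\le\Delta\varrho_k+2\mu_k\varrho_k .
\end{equation}

Third, let $d\ge\rho/4$ and let $I$ be an interval of $r=\lceil1/d\rceil\le\ell$
sites. We claim that
\begin{equation}\label{excl}
\sum_{x\in I}\epsilon_k(x)\ge\frac{Ud}2\sum_{x\in I}\big(\varrho_k(x)-2d\big).
\end{equation}
For $u$ on $I$ and $y\in I$ we have
$\|u\|^2/r\le2|u(y)|^2+2(r-1)\|\nabla u\|^2$. So two particles in $I$ satisfy
\[
U\1\{x_1=x_2\}+U(r-1)T_1\ge U/(2r),
\]
where $T_1$ is the Neumann kinetic energy of the first. Let $h=\lceil dr\rceil$. Then
$d\le h/r\le2d$. Also $Uh(r-1)\le1$, because $r>1$ implies $h\le2$ and $r-1<1/d$.
If $I$ contains $n$ particles, sum the inequality over the pairs $i<i'\le i+h$ with
$i\le n-h$. The Neumann energy of $I$ is then at least $\frac{Uh}{2r}(n-h)$. It is
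also non-negative, and \eqref{excl} follows.

For the upper bound take $k=N$ and $d=16\rho$, and choose $I$ to maximise
$\mathsf s=\sum_I\varrho_N$. Then $\sum_I\Delta\varrho_N\le0$. So \eqref{schr} and
\eqref{excl} give $8g(\mathsf s-2dr)\le4g\,\mathsf s$, that is,
$\mathsf s\le64\rho r$.

For the lower bound take $k=N+1$ and $d=\rho/4$, and sum \eqref{schr} and
\eqref{excl} over the ring. This gives $\mu_{N+1}\ge g/32$. In \eqref{add} let $u$ be
the Dirichlet ground state of an interval of $40\ell$ sites. Then
$\|\nabla u\|^2\le g/160$ and $u^2\le1/(20\ell)$. Since
$\frac1{32}-\frac1{50}-\frac1{160}=\frac1{200}$, the sum of $\varrho_N$ over this
interval is at least $\nu/10$.

A tame function varies by a bounded factor on each of these intervals. Averaging
over their translates proves the lemma.
\end{proof}

\begin{lemma}\label{L-exp}
For tame $f$, in operator norm on the $N$-particle space,
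\[
\big\|\ex^{n(f)}\ex^{-\tau(H-E_N)}\big\|\le\ex^{C\rho\|f\|_1},\qquad
\big\|\ex^{-n(f)}\ex^{-\tau(H-E_N)}\big\|\le\ex^{-c\rho\|f\|_1}.
\]
\end{lemma}

\begin{proof}
For neighbours $x,y$ we have $|f(x)-f(y)|\le2f(x)/\ell$. So for $|s|\le1$,
\begin{align*}
\operatorname{Re}\big(\ex^{sn(f)}H\ex^{-sn(f)}\big)
&=H-\sum_{x}\big[\cosh(sf(x+1)-sf(x))-1\big](a_x^*a_{x+1}+a_{x+1}^*a_x)\\
&\ge H-n(f)/(2\tau),
\end{align*}
where we used $a_x^*a_y+a_y^*a_x\le n_x+n_y$. Let
$\phi_t=\ex^{\pm tn(f)/\tau}\ex^{-t(H-E_N)}\phi$ for $0\le t\le\tau$. Then
$\frac{\d}{\d t}\log\|\phi_t\|\le E_N-\inf\operatorname{spec}H_\pm$, where
\[
H_+=H-\frac3{2\tau}n(f),\qquad H_-=H+\frac1{2\tau}n(f).
\]
Both operators have potentials with oscillation at most $g/50$. We evaluate them in
their own ground states and apply Lemma~\ref{L-dens}. This gives
$\inf\operatorname{spec}H_+\ge E_N-C\rho\|f\|_1/\tau$ and
$\inf\operatorname{spec}H_-\ge E_N+c\rho\|f\|_1/\tau$.
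\end{proof}

Now let $z_1,\dots,z_K\in\Lambda$ be at least $3\ell$ apart. Fix $q\in(0,1)$. In a
configuration \eqref{FK}, mark each step independently as \emph{light} with
probability $q$, and as \emph{heavy} otherwise. The steps between slices $i-2$ and
$i+2$ join up into $N$ paths of duration $4\tau$, which we call the
\emph{$i$-trajectories}. A random set is \emph{rare} if it is $p$-sparse for some
$p=p(g_0,q,\nu)$ that tends to $0$ as $\nu\to\infty$. We take $M$ to be a multiple
of $6$, so large that the $N$-particle space has dimension at most $2^{M/6}$.

\begin{lemma}\label{L-paths}
There are constants $A\ge10$ and $c_1,C_1$, independent of $q$, such that the
following hold for all $(b,i)$ outside a rare set.
\begin{enumerate}
\item[(i)] At least $c_1q^4\nu$ of the $i$-trajectories have four light steps and
stay within distance $A\ell$ of $z_b$.
\item[(ii)] At most $C_1\nu$ of the $i$-trajectories come within distance $2A\ell$
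of $z_b$.
\item[(iii)] At most $C_1q\nu$ of those in {\rm(ii)} contain a light step.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one residue class of $i$ modulo $6$. The periods
$[(i-3)\tau,(i+3)\tau]$ then partition the time circle. Suppose that we insert
non-negative symmetric functionals $F_i$ in some of the periods. Let $T_i$ be the
corresponding Feynman--Kac operators on the symmetric space, multiplied by
$\ex^{6\tau E_N}$. H\"older's inequality for the Schatten norm of order $M/6$,
together with $Z\ex^{\beta E_N}\ge1$ and the choice of $M$, gives
\begin{equation}\label{Holder}
\E\prod_iF_i\le\prod_i2\|T_i\| .
\end{equation}
In one period, let $\Zc$ be any non-empty subset of $\{z_1,\dots,z_K\}$. We
parametrise trajectories by $[0,4\tau]$.

For a small constant $t$, the function $f=t\sum_{z\in\Zc}\ex^{-|\cdot-z|/\ell}$ is
tame. Insert $\ex^{-n(f)}$ at slice $i-2$. By Lemma~\ref{L-exp},
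$\|T_i\|\le\ex^{-ct\nu|\Zc|}$. By \eqref{Holder} and Markov's inequality, outside a
rare set we have
\begin{equation}\label{lower}
\sum_X\ex^{-|X_0-z_b|/\ell}\ge c'\nu ,
\end{equation}
where the sum runs over the $i$-trajectories.

Next let $D(X)$ be the diameter of the trajectory $X$, lifted to $\Z$. Consider
functionals $h_z$ with
\begin{equation}\label{hz}
0\le h_z(X)\le\min\big\{1,\ \kappa\,\ex^{D(X)/\ell}\ex^{-|X_s-z|/(2\ell)}\big\}
\quad\text{for all }s .
\end{equation}
We claim that, outside a rare set,
\begin{equation}\label{upper}
\sum_Xh_{z_b}(X)\le C'\kappa\nu ,
\end{equation}
where $C'$ does not depend on the fixed number $\kappa$.

By \eqref{hz}, $\sum_zh_z\le C_\kappa(1+D/\ell)$. So for $t\le1/C_\kappa$,
\[
F:=\exp\Big(t\sum_{z\in\Zc}h_z\Big)-1\le t\,\ex^{1+D/\ell}\sum_{z\in\Zc}h_z .
\]
Put $\mathsf k(x,y)=\ex^{8g\tau}\int F\,\d\P^{(4\tau)}_{x,y}$. Under the free walk
$\ex^{2D/\ell}$ has bounded mean. So the row and column sums of $\mathsf k$ are at most
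\[
f:=Ct\kappa\sum_{z\in\Zc}\ex^{-|\cdot-z|/(2\ell)},
\]
which is tame if $t$ is small. Let $T$ be the Feynman--Kac operator for time $4\tau$
with the insertion $\prod_X(1+F(X))$, multiplied by $\ex^{4\tau E_N}$. Expand the
product. For the trajectories that carry a factor $F$, drop the potential and all
interactions, which are non-negative. Lemma~\ref{L-dens} gives
$E_{N-k}\ge E_N-2gk$. So for non-negative symmetric $\phi,\phi'$,
\begin{align*}
\langle\phi',T\phi\rangle
&\le\sum_{k\ge0}\frac1{k!}\sum_{\mathbf x,\mathbf y\in\Lambda^k}
 \prod_{l=1}^k\mathsf k(x_l,y_l)\,
 \|a_{y_1}\cdots a_{y_k}\phi'\|\,\|a_{x_1}\cdots a_{x_k}\phi\|\\
&\le\|\ex^{n(f)/2}\phi'\|\,\|\ex^{n(f)/2}\phi\| .
\end{align*}
The last step uses the Cauchy--Schwarz inequality and the identity
\[
\sum_k\frac1{k!}\sum_{\mathbf x}\prod_lf(x_l)\,\|a_{x_1}\cdots a_{x_k}\phi\|^2
=\Big\langle\phi,\prod_x(1+f(x))^{n_x}\phi\Big\rangle .
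\]
Since $T_i=\ex^{-\tau(H-E_N)}T\ex^{-\tau(H-E_N)}$ has a non-negative kernel,
Lemma~\ref{L-exp} gives $\|T_i\|\le\ex^{Ct\kappa\nu|\Zc|}$. Now \eqref{Holder} and
Markov's inequality prove \eqref{upper}.

We apply \eqref{upper} twice. The functional
$h_z=\ex^{-|X_0-z|/\ell}\1\{\max_s|X_s-z|>A\ell\}$ satisfies \eqref{hz} with
$\kappa=\ex^{-A/2}$. Indeed, where it is non-zero, $|X_0-z|$ is at least both
$A\ell-D$ and $|X_s-z|-D$. Choose $A$ with $C'\ex^{-A/2}\le c'/2$. By \eqref{lower},
at least $c'\nu/2$ trajectories then stay within $A\ell$ of $z_b$. For sites more
than $2A\ell$ apart these families are disjoint, so their marks are independent.
Splitting the sites into boundedly many classes and using Chernoff's bound gives
(i).

The functional $h_z=\1\{\min_s|X_s-z|\le2A\ell\}$ satisfies \eqref{hz} with
$\kappa=\ex^A$, which gives (ii). If we count only trajectories with a light step,
averaging over the marks multiplies $F$ by at most $4q$. This gives (iii).
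\end{proof}

\subsection{The space-time loop soup}\label{S-embed}

\begin{proof}[Proof of Theorem~\ref{THM-embed}]
Choose $z_1,\dots,z_K$ in cyclic order, including $x$ and $y$, with $K$ even and all
gaps in $[3\ell,5\ell]$. This is possible because an arc of length $d\ge12\ell$ can
be cut in this way into $\lfloor d/(3\ell)\rfloor$ pieces, and also into one piece
fewer. \emph{Cell} $b$ is $[z_b-\ell,z_{b+1}-\ell)$, and its \emph{gate} is
$[z_b,z_b+\ell)$.

We identify the vertex $(b,i)$ of $\Gc$ with the \emph{block} formed by cells $b$
and $b+1$ in slab $i$. The blocks of one slab partition $\Lambda$. An edge entering
row $i$ corresponds to the cell that its two blocks share, taken at slice $i$.

\step{Step 1: Mobile steps.}
Call a block $u$ \emph{open} if at most $C_1\nu$ heavy steps of its slab visit it.
For $x',y'$ in the gates of $u$, define a measure on paths as follows. Restrict
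$\P^{(\tau)}_{x',y'}$ to the paths that stay in $u$, and weight them with their factors
in \eqref{FK} from $V$ and from the heavy steps. Write this measure as
$\kappa_u(x',y')\,Q^u_{x',y'}$, where $Q^u_{x',y'}$ is a probability measure. For open
$u$, Jensen's inequality with \eqref{stay} and \eqref{meet} gives
\[
c_2/\ell\le\kappa_u(x',y')\le C/\ell .
\]
In particular \eqref{meet} applies to $Q^u_{x',y'}$.

Consider a light step that stays in an open block $u$ and has both ends $x',y'$ in
its gates. Declare it \emph{mobile}, independently, with probability
$c_2/(\ell\kappa_u(x',y'))\ge c$. Apart from its interaction with other light steps,
a mobile step has the weight
\begin{equation}\label{flat}
\frac{qc_2}{\ell}\,Q^u_{x',y'}(\d X),
\end{equation}
whose mass does not depend on its ends. A point is \emph{free} if its incoming and
outgoing steps are both mobile. For $e\in\Ec$, let $m_e$ be the number of free points
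in the corresponding gate.

\step{Step 2: There are many free points.}
We show that $m_e\ge2c_3q^4\nu$ outside a rare set, for a constant $c_3>0$. Let $e$
correspond to cell $b$ at slice $i$. Call an $i$-trajectory \emph{eligible} if its
steps are light, its two ends are within $A\ell$ of $z_b$, and it stays within
$2A\ell$ of $z_b$. By Lemma~\ref{L-paths} we need only consider edges that have at
least $c_1q^4\nu$ eligible trajectories and satisfy (ii). Both blocks of such an edge
are open.

Call an eligible trajectory \emph{well placed} if it is in the gate of cell $b$ at
slices $i-1,i,i+1$ and stays in the cell in between. Condition on its ends and on
the rest of the configuration, including labels and light marks, before mobility is
decided. Its law is then a bridge of duration $4\tau$, confined to distance $2A\ell$
and weighted by a factor at most $1$. The total mass is at most $C/\ell$. Applying
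\eqref{stay} four times, we see that the well placed paths have free mass at least
$c/\ell$. By Jensen's inequality, \eqref{meet} and (ii), their weighted mass is also
at least $c/\ell$. So the trajectory is well placed with conditional probability at
least $c$. If it is, its point at slice $i$ is free with probability at least $c$.

Split the edges into boundedly many classes, such that within a class the slices
agree modulo $6$, and sites at the same slice are more than $4A\ell$ apart. Within a
class, resampling one eligible trajectory changes neither the eligible families nor
the counts in (ii). Hence the $m_e$ jointly dominate independent binomial variables
with means at least $cq^4\nu$. Chernoff's bound proves the claim.

\step{Step 3: The conditional law of $m$.}
Let $\omega_0$ consist of the points that are not free and the steps that are not
mobile, with their marks. It determines the open blocks and the measures $Q^u$. It
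also determines which non-free points are starts or ends of mobile steps. Let
$k_u^-$ and $k_u^+$ be the numbers of these starts and ends in the block $u$. The
number of mobile steps in $u$ is
\begin{equation}\label{balance}
k_u(m):=k_u^++\sum_{e\text{ leaving }u}m_e
 =k_u^-+\sum_{e\text{ entering }u}m_e .
\end{equation}
The second equality fixes $\dv m$, and the particle number fixes the flux. This
defines the sector $\Sigma$.

Summing over the labels of the free points replaces the factors $1/N!$ by
$\prod_e1/m_e!$ times a function of $\omega_0$. Attach to each edge an infinite list
of independent uniform sites of its gate. The sum over the positions of the free
points of $e$ equals $\ell^{m_e}$ times the expectation in which they are placed at
the first $m_e$ entries of the list. We include the lists in $\omega_0$.

Mobile steps in different blocks do not interact. By \eqref{flat}, the law of $m$
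given $\omega_0$ is therefore proportional to $\prod_uW_u(m)$ on the non-negative
integer flows in $\Sigma$, where
\begin{equation}\label{Wv}
W_u(m)=\Big(\frac{qc_2}\ell\Big)^{k_u}k_u!\;\Xi_u
 \prod_{e\text{ leaving }u}\frac{\ell^{m_e}}{m_e!}
\end{equation}
for open $u$, and $W_u=\1\{k_u=0\}$ otherwise. Here $\Xi_u$ is an expectation over a
uniform bijection from the starts to the ends in $u$ and independent paths with the
laws $Q^u$. The integrand is the interaction factor of these paths with each other
and with the light steps of $\omega_0$.

Suppose that at most $3C_1q\nu$ light steps are involved. We claim that moving one
start or end, or adding one start and one end, changes $\log\Xi_u$ by at most $Cq$.
Couple the two bijections so that each has at most two pairs that the other lacks.
To add a start $x'$ and an end $y'$ to $k$ pairs, match them to each other with
probability $1/(k+1)$, and otherwise replace a uniform pair $(x'',y'')$ by
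$(x'',y')$ and $(x',y'')$. Use the same paths for the common pairs. Deleting a path
increases the integrand. By Jensen's inequality and \eqref{meet}, inserting a path
multiplies its conditional mean by at least $\ex^{-Cq}$. This works in both
directions and proves the claim.

\step{Step 4: The box ensemble.}
Let $S'$ be a large integer. For each edge choose, independently and uniformly, one
of the $S'$ intervals $I_e^0$ of $S'$ integers that contain $m_e$. Call a block $u$
\emph{regular} if it is open, \eqref{balance} has a solution in
$\prod_{e\ni u}I^0_e$, and all $m$ in this product satisfy two conditions:
\begin{itemize}
\item $m_e\ge c_3q^4\nu$ for the four edges at $u$;
\item $k_u(m)$ plus the number of light steps of $\omega_0$ that visit $u$ is at most
$2C_1q\nu$.
\end{itemize}
Regularity depends only on $\omega_0$ and the $I_e^0$. For $\nu$ large in terms of
$S'$ and $q$, Lemma~\ref{L-paths} and Step~2 show that the irregular blocks are rare.

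For regular $u$, choose a solution $m^0$ of \eqref{balance} by a fixed rule. In
$\log W_u$, replace $\Xi_u$ by its value at $m^0$, and replace the logarithms of the
factorials by their first order Taylor polynomials at $m^0$. This gives an affine
function $l_u(m)$. By Step~3, and since $\frac{\d^2}{\d y^2}\log y!\le1/y$, every
solution of \eqref{balance} in $\prod_{e\ni u}I_e^0$ satisfies
\begin{equation}\label{linear}
|\log W_u(m)-l_u(m)|\le\varepsilon:=C\Big(qS'+\frac{S'^2}{q^4\nu}\Big).
\end{equation}
Put $A_u=\ex^{l_u-\varepsilon}$ for regular $u$ and $A_u=0$ otherwise. Declare $u$
\emph{good} with probability $A_u/W_u$, independently, and let $B$ be the set of the
other blocks. This amounts to the expansion
\begin{equation}\label{expand}
\prod_uW_u=\sum_B\prod_{u\notin B}A_u\prod_{u\in B}(W_u-A_u).
\end{equation}
Let $I_e=\{m_e\}$ if $e$ has an end in $B$, and $I_e=I_e^0$ otherwise. Put
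$\omega=(\omega_0,I^0,B,I)$. Given $\omega$, the factors for $u\in B$ are constant and
the others are exponentials of affine functions. So $(m,\omega)$ is a box ensemble.

An $S$-tight edge is of one of three kinds. It may have $m_e$ within $3S$ of the
complement of $I_e^0$; these edges are $(6S/S')$-sparse. It may touch a regular block
in $B$; these blocks are $2\varepsilon$-sparse. Or it may touch an irregular block;
these are rare. Choose $S'$ large, then $q$ small, and then $\delta$ small, recalling
that $\nu\ge\delta^{-1/2}$. The $S$-tight edges are then $p$-sparse. From here on,
constants may also depend on $S$ and $p$.

\step{Step 5: Winding and sources.}
Compute $\mathcal W$ at the bond between cells $0$ and $1$. A mobile step can cross it
only in a block $(0,i)$. The net number of crossings in this block is the number of
ends in cell $1$ minus the number of starts in cell $1$. Summing over $i$ shows that
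$\mathcal W-\wind(m)$ is a function of $\omega_0$. This proves the second inequality
in \eqref{embed}.

Let $e_x,e_y$ be the edges entering row $0$ whose gates contain $x,y$, and let $v,v'$
be their heads. At least three gaps separate $x$ from $y$, so $v\ne v'$. Also
$|v-v'|\le|x-y|/(3\ell)+1\le|x-y|/\ell$.

Apply the same marking to the path representation of
$\tr(a_x^*a_y\ex^{-\beta H})$. Keep only the terms in which the extra step starting
at $x$ and the extra step ending at $y$ are mobile. Then $\omega_0$ has the same form
and weight as before. Let $m_e$ again count free points, but add $1$ to $m_{e_y}$.
Relative to \eqref{balance}, the block $v$ has one more start and $v'$ has one fewer,
while the flux is unchanged. So $m$ ranges over $\Sigma^+$.

The weights \eqref{Wv} change in two ways. First, there is the extra factor
$m_{e_y}/\ell$, which is at least $c_3q^4\rho$ if $v'$ is regular. Second, at $v$ and
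at the two ends of $e_y$, one start or end in $\Xi_u$ is added, removed or moved. The
bound \eqref{linear} covers this change if its constant $C$ is large enough. So at
these blocks the weight is still at least $A_u$. Use this lower bound there, and use
\eqref{expand} at all other blocks. On $\Oc$, none of these blocks is in $B$. Hence
every $\omega\in\Oc$ occurs with the weight that it has in $Z$, with $Z_\omega(\Sigma)$
replaced by $Z_\omega(\Sigma^+)$. It follows that
\[
\frac{\tr(a_x^*a_y\ex^{-\beta H})}Z\ge
 c_3q^4\rho\;\E\Big[\1_\Oc\frac{Z_\omega(\Sigma^+)}{Z_\omega(\Sigma)}\Big].
\]
Exchanging $x$ and $y$ leaves the left side unchanged and replaces $\Sigma^+$ by
$\Sigma^-$. Averaging the two bounds proves the first inequality in \eqref{embed}.
\end{proof}

\subsection{The ground state}\label{S-end}

\begin{proof}[Proof of Theorem~\ref{THM-main}]
Choose $S\ge S_0$ so that the exponent $C/S^2$ in Theorem~\ref{THM-flow} is at most
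$\eta$. Apply Theorem~\ref{THM-embed} with this $S$ and $p=p_0$, and require
$L\ge5K_0\ell$. Since $M/K\ge3\beta/(\ell L)$, the two theorems give
\[
\frac{\tr(a_x^*a_y\ex^{-\beta H})}{\tr\ex^{-\beta H}}
 \ge c\rho\Big(\frac{|x-y|}\ell\Big)^{-\eta},\qquad
\frac{\tr\ex^{-\beta H(\theta)}}{\tr\ex^{-\beta H}}
 \le2\exp\Big(-\frac{c\,\theta^2\beta}{\ell L}\Big)
\]
along a sequence $\beta\to\infty$. The space is finite-dimensional and the ground
state is unique. So the first ratio tends to $\rho^{(1)}(x,y)$. The logarithm of the
second, divided by $-\beta$, tends to $E(\theta)-E(0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR}]
Keep $N$ fixed and let the mesh $h=\mathsf L/L$ tend to $0$. Put $\rho=h\mathsf r$,
$U=h\mathsf u$ and $V(x)=h^2\mathsf V(hx)$. Then \eqref{hyp} holds for small $h$, and
$h\ell\to\xi$. We regard lattice wave functions as step functions, so that
$h^{-2}H(\theta)$ is the finite difference approximation of the continuum form.

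Sampling smooth functions shows that the upper limit of the lattice ground state
energies is at most the continuum one. Conversely, the lattice ground states are
bounded in the discrete $H^1$ norm. So a subsequence converges in $L^2$ to an $H^1$
function with the twisted boundary condition, and the kinetic energy is lower
semicontinuous along it. By the one-dimensional Sobolev inequality, each contact
term differs by $O(\sqrt r)$, uniformly in $h\le r$, from its average over
$|x_i-x_k|\le r$. So the contact terms converge as well.

Hence the energies converge. For $\theta=0$ the ground states converge in $L^2$ to the
unique positive continuum ground state. Then $h^{-1}\rho^{(1)}$ converges in $L^2$, and
both bounds of Theorem~\ref{THM-main} pass to the limit.
\end{proof}

\end{document}
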